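# Gaussians maximize the Strichartz inequality for large time exponents, in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $q_0$ such that, in every dimension and for every admissible pair with $q\ge q_0$, Gaussians are the only maximizers of the $L^2\to L^q_tL^r_x$ Strichartz inequality for the Schrödinger equation. For $q=r$ we prove that the Gaussian constant is asymptotically sharp as the dimension grows. One ingredient is a dimension-free stability theorem for the sharp Hausdorff–Young inequality.

## 1. Results

Call $(q,r)$ *admissible* in dimension $d$ if $2<q,r<\infty$ and $2/q+d/r=d/2$. Let $\mathbf S_{q,r}$ be the best constant in
$$\|e^{it\Delta/2}f\|_{L^q_tL^r_x(\mathbb R\times\mathbb R^d)}\le \mathbf S_{q,r}\|f\|_2 .$$
The Gaussians $c\,e^{-a|x|^2+\beta\cdot x}$, with $\operatorname{Re}a>0$ and $\beta\in\mathbb C^d$, give the lower bound $\mathbf G_{q,r}=(2/r)^{d/(2r)}$. Equality was conjectured by Hundertmark and Zharnitsky [HZ] for $q=r$, and by Gonçalves [Go] in general.

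**Previous results.** To my knowledge, $\mathbf S_{q,r}$ was known for only three triples $(q,r,d)$: $(6,6,1)$ and $(4,4,2)$ [OT, Fo, HZ], and $(8,4,1)$ [Ca, BBCH]. The proofs use even exponents to reduce the problem to a quadratic form. So do the refinements under parity constraints by Gonçalves–Zagier [GZ] and Suzuki [Su].

Shao [Sh] proved that maximizers exist for every admissible pair. Gonçalves and Negro [GN] proved that Gaussians are local maximizers when $q=r$. Gonçalves, Negro and Oliveira e Silva [GNO] determined the range of local maximality, apart from threshold exponents. In particular, the general conjecture fails for some exponents when $d\le4$, for example when $d=1$ and $q<5$. They left global maximality open in the remaining range.

**Theorem A.** *There is an absolute constant $q_0$ such that, for every $d\ge1$ and every admissible pair with $q\ge q_0$,*
$$\|e^{it\Delta/2}f\|_{L^q_tL^r_x}\le (2/r)^{d/(2r)}\|f\|_2 .$$
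*Equality holds if and only if $f=c\,e^{-a|x|^2+\beta\cdot x}$ as above.*

These are the first sharp $L^2$ Strichartz inequalities for this equation in dimensions $d\ge3$, and the first with non-even exponents. The range of $q$ does not shrink with the dimension. The constant $q_0$ is effective, but I have not computed it.

Theorem A does not reach the diagonal $q=r$, which remains open for $d\ge3$. There we prove the conjecture asymptotically.

**Theorem B.** *For $d\ge2$ and all admissible pairs with $q\ge r$,*
$$1\le \mathbf S_{q,r}/\mathbf G_{q,r}\le 1+C(\log d/d)^{2/3},$$
*with $C$ absolute. In particular, the best constant for $q=r=2+4/d$ tends to $e^{-1/2}$.*

For the third result, let $\hat g$ be the unitary Fourier transform. Let $b_r$ be Beckner's sharp constant [Be] in $\|\hat g\|_r\le b_r\|g\|_{r'}$. Its extremizers [Li1] form the set
$$\mathcal G=\{c\,e^{-x\cdot Qx+\beta\cdot x}:\ c\in\mathbb C,\ \beta\in\mathbb C^d,\ Q\text{ real positive definite}\}.$$
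Put
$$R(g)=\frac{\|\hat g\|_r}{b_r\|g\|_{r'}},\qquad \varrho(g)=\inf_{\Gamma\in\mathcal G}\frac{\|g-\Gamma\|_{r'}}{\|g\|_{r'}} .$$

**Theorem C.** *There are absolute constants $c>0$ and $r_0>2$ such that, for all $d\ge1$, $2<r\le r_0$ and $0\ne g\in L^{r'}(\mathbb R^d)$,*
$$R(g)\le 1-c\,(r-2)\,\varrho(g)^2 .$$

Christ [Ch1] proved quadratic stability for every $2<r<\infty$, with an ineffective constant depending on $d$ and $r$. We need both the independence of $d$ and the factor $r-2$.

**Plan.** Section 3 proves Theorem C. Section 4 bounds $\mathbf S_{q,r}$ almost sharply by passing to phase space. Section 5 combines these results to show that every maximizer is close to a Gaussian. Section 6 shows that such a maximizer is a Gaussian. Section 7 proves Theorem B.

## 2. Preliminaries

Constants $C,c$ are positive and absolute unless indicated. They never depend on $d$. Unlabelled norms are $L^2$ norms or operator norms on $L^2$. Set
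$$\delta=1-\frac2r,\qquad \theta=\frac2q=\frac{d\delta}2 ,$$
so that $\delta\le2\theta$. Let
$$G=\pi^{-d/4}e^{-|x|^2/2},\qquad N=\tfrac12(-\Delta+|x|^2-d),\qquad U_t=e^{-itN}.$$
Then $U_{\pi/2}$ is the Fourier transform and $U_\pi f(x)=f(-x)$. We write $\mathbb E_t$ for the average over $t\in[0,\pi)$.

The lens transform (see [GNO, §2]) gives
$$\|e^{it\Delta/2}f\|^q_{L^qL^r}=\pi\,\mathbb E_t\|U_tf\|_r^q .$$
Put $S=(\mathbf S_{q,r}/\mathbf G_{q,r})^2\ge1$. By Hölder's inequality, every function $\nu(t)\ge0$ satisfies
$$\mathbb E_t\,\nu^{1-\theta}\|U_tf\|_r^2\le S\,\|G\|_r^2\,(\mathbb E_t\nu)^{1-\theta}\|f\|^2. \tag{1}$$
Beckner's theorem and Mehler's formula give
$$\|U_t\|_{r'\to r}=b_r|\sin t|^{-\theta},\qquad b_r=\|G\|_r/\|G\|_{r'}\le\|G\|_r^2. \tag{2}$$
For $\delta\le\frac12$, direct expansion gives
$$\|G\|_r^2=(\pi e)^{-d\delta/2}e^{O(d\delta^2)},\qquad b_r=(\pi e)^{-d\delta/2}e^{O(d\delta^3)}. \tag{3}$$

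We also write $N$ for the Hermite degree operator on $L^2(\gamma)$, where $\gamma$ is a centered Gaussian probability measure. For $\gamma=G^2dx$ the two meanings agree under multiplication by $G$. The spectral projections of $N$ are denoted $\Pi_n$, $\Pi_{\le n}$, and so on. Put
$$D=\min(1,\delta(N+1)).$$
We use Nelson's hypercontractive estimate $\|\Pi_{\le n}g\|_{L^p(\gamma)}\le(p-1)^{n/2}\|g\|_{L^2(\gamma)}$ for $p\ge2$.

The next three lemmas are used in both Sections 3 and 6. Let $\Phi_p(z)=\frac2p(|1+z|^p-1-p\operatorname{Re}z)$.

**Lemma 1.** *For $0<\lambda<1$ there is $M=M(\lambda)\ge1$ such that, for $\delta\le\frac14$ and $z\in\mathbb C$,*
$$\Phi_r(z)\le\max(1,M|z|^r)^{\delta}\big[(1+\lambda\delta)|z|^2+(r-2)(\operatorname{Re}z)^2\big],$$
$$\Phi_{r'}(z)\ge\max(1,M|z|^{r'})^{-\delta}\big[(1-\lambda\delta)|z|^2-(2-r')(\operatorname{Re}z)^2\big].$$

*Proof.* Both brackets equal $|z|^2e^{O(\delta)}$. For $p\in\{r,r'\}$, Taylor's formula gives
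$$\Phi_p(z)=|z|^2\int_0^1 2(1-s)|1+sz|^{p-2}\big(1+(p-2)\cos^2\alpha_s\big)\,ds,$$
where $\alpha_s$ is the angle between $z$ and $1+sz$. For $|z|\le\frac12$ this is $|z|^2+(p-2)(\operatorname{Re}z)^2+O(\delta|z|^3)$. That proves both claims for $|z|\le c\lambda$.

For $|z|\ge c\lambda$ we have $\int_0^1|s+1/z|^{\pm2/3}ds\le C_\lambda$, so Jensen's inequality gives $\Phi_p(z)=|z|^pe^{O_\lambda(\delta)}$. Since $r\delta=r-2$ and $r'\delta=2-r'$, a large $M$ works. ∎

**Lemma 2.** *Suppose $\Sigma\ge1$, $\int\Sigma\,d\gamma\le m$ and $\delta\le\frac1{20}$. Then, in $L^2(\gamma)$,*
$$\|(\Sigma^\delta-1)\Pi_{\le1/\delta}\,g\|\le C_m\|Dg\|.$$

*Proof.* Assume $g=\Pi_{\le1/\delta}g$. The set $\{\Sigma>e^y\}$ has measure at most $me^{-y}$. Hypercontractivity with $p=4$ gives
$$\|1_{\{\Sigma>e^y\}}g\|\le\|\Pi_{>y/4}g\|+(me^{-y})^{1/4}3^{y/8}\|g\|\le\|\Pi_{>y/4}g\|+m^{1/4}e^{-y/10}\|g\|.$$
Square this and integrate over $y>0$ against $d[(e^{\delta y}-1)^2]$. The result is
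$$\|(\Sigma^\delta-1)g\|^2\le2\|(e^{4\delta N}-1)g\|^2+C_m\delta^2\|g\|^2\le C_m\|Dg\|^2.\qquad∎$$

**Lemma 3.** *Let $K,K_0$ be bounded self-adjoint operators, with $K_0$ commuting with $N$. For a real number $\kappa$ put*
$$A=\kappa+(1-K)/\delta,\qquad A_0=\kappa+(1-K_0)/\delta.$$
*Suppose $A\ge1$, $A_0\ge c_0D/\delta$, and*
$$|\langle(K-K_0)h,h'\rangle|\le\varepsilon\|Ah\|\,\|Dh'\|\quad\text{for all }h,h'.$$
*If $A_0\ge\psi(N)$ for a bounded function $\psi\ge1$, then $A\ge\psi(N)-\varepsilon\|\psi\|_\infty^2/c_0$.*

*Proof.* Since $D$ and $A_0$ commute, $\|DA_0^{-1}\|\le\delta/c_0$. Hence
$$A^{-1}-A_0^{-1}=\delta^{-1}A_0^{-1}(K-K_0)A^{-1}$$
has norm at most $\varepsilon/c_0$. Thus $A^{-1}\le\psi(N)^{-1}+\varepsilon/c_0$. Invert this inequality. ∎

## 3. Proof of Theorem C

### 3.1 Near the Gaussians

We first find an absolute $\eta_0>0$ such that
$$\delta\le\eta_0,\quad 0<\eta:=\varrho(g)\le\eta_0\quad\Longrightarrow\quad R(g)\le1-c\delta\eta^2. \tag{4}$$
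Fix a small $\lambda$, to be chosen at the end, and an integer $L\ge3+1/\lambda$. In this subsection $o(1)$ tends to zero as $\eta+\delta\to0$ with $\lambda$ fixed, uniformly in $d$ and $g$.

Let $\gamma$ be the standard Gaussian measure. Write $g(x)=\phi(\sqrt{r'}x)e^{-|x|^2/2}$, and put $T_0=\omega^N$ with $\omega=-i\sqrt{r'-1}$. As in [Be],
$$R(g)=\|T_0\phi\|_{L^r(\gamma)}/\|\phi\|_{L^{r'}(\gamma)}.$$
In particular $T_0:L^{r'}(\gamma)\to L^r(\gamma)$ has norm one. All norms in this subsection refer to $\gamma$.

Both $R$ and $\varrho$ are invariant under affine changes of variable, modulations and scalar multiplication. We may therefore assume
$$\phi=1+v,\qquad \int v\,d\gamma=0,\qquad\|v\|_{r'}\le C\eta.$$
With $M$ from Lemma 1, define
$$\Sigma_1=\max(1,M|v|^{r'}),\qquad\Sigma_2=\max(1,M|T_0v|^r),$$
$$E_j=\{\Sigma_j>1\},\qquad W_j=\Sigma_j^{\delta/2},\qquad T=W_2T_0W_1 .$$

**A spectral estimate for $T$.** We have $\int_{E_j}\Sigma_j=o(1)$. Choose $B\to\infty$ with $B\int_{E_j}\Sigma_j\le1$ and $\delta\log B\le1$. Let $J_j$ equal $B^{\delta/2}$ on $E_j$ and $1$ elsewhere. Hölder's inequality and the bound on $T_0$ give $\|J_2TJ_1\|\le2^\delta$. In particular $\|T\|\le2^\delta$.

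Apply this bound to $J_1^{-1}h$. With $A=3+(1-T^*T)/\delta$, we obtain
$$\langle Ah,h\rangle\ge\|h\|^2+\tfrac12\log B\,\big(\|1_{E_1}h\|^2+\|1_{E_2}Th\|^2\big).$$
Also $\|T^*Th-h\|\le4\delta\|Ah\|$. Therefore
$$\|1_{E_1}T^*Th\|+\|1_{E_2}Th\|+\|1_{E_1}h\|\le o(1)\|Ah\|. \tag{5}$$

We have the identity
$$T^*T-T_0^*T_0=(1-W_1^{-1})T^*T+T_0^*(W_2-W_2^{-1})T+T_0^*T_0(W_1-1).$$
The three functions
$$(1-W_1^{-1})h',\qquad(W_2-W_2^{-1})T_0h',\qquad(W_1-1)T_0^*T_0h'$$
are supported in $E_1,E_2,E_1$ respectively, and have norm at most $C\|Dh'\|$. For $\Pi_{\le1/\delta}h'$ this is Lemma 2. For $\Pi_{>1/\delta}h'$ it holds because $D=1$ there, and the three operators are bounded by Hölder's inequality and the bound on $T_0$.

Together with (5), this verifies the hypothesis of Lemma 3 for $K=T^*T$ and $K_0=T_0^*T_0$, with $\varepsilon=o(1)$. Since $K_0\le e^{-2\delta N}$, we have $A_0\ge cD/\delta$ and $A_0\ge3+2\min(N,L)-o(1)$. Hence
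$$1-T^*T\ge\delta\big(2\min(N,L)-o(1)\big). \tag{6}$$
Lemma 2 and the identity $T-T_0=W_2T_0(W_1-1)+(W_2-1)T_0$ also give
$$\|(T-T_0)\Pi_{<L}\|=o(1). \tag{7}$$

**The deficit.** Put $a=W_1^{-1}v\in L^2$ and $a_n=\Pi_na$, so that $Ta=W_2T_0v$. Bernoulli's inequality gives
$$\|\phi\|_{r'}^2\ge1+\int\Phi_{r'}(v),\qquad \|T_0\phi\|_r^2\le1+\int\Phi_r(T_0v).$$
Let $\mathcal D=\delta^{-1}(\|\phi\|_{r'}^2-\|T_0\phi\|_r^2)$. By Lemma 1 and (6),
$$\mathcal D\ge2\langle\min(N,L)a,a\rangle-2\|\operatorname{Re}a\|^2-2\|\operatorname{Re}Ta\|^2-(2\lambda+o(1))\|a\|^2 .$$
By (7),
$$\|\operatorname{Re}Ta\|^2\le(1+\lambda)\sum_{n<L}\|\operatorname{Re}((-i)^na_n)\|^2+(1+\lambda^{-1})\|\Pi_{\ge L}a\|^2+o(1)\|a\|^2.$$
Lemma 2 and duality give
$$\|\Pi_{\le2}(v-a)\|\le C\delta\|a\|. \tag{8}$$
In particular $|a_0|\le C\delta\|a\|$.

Now add the contributions to $\mathcal D$ degree by degree, apart from the errors in $\lambda$ and $o(1)$. Degree $1$ contributes $0$. Degree $2$ contributes $4\|\operatorname{Im}a_2\|^2$. Each degree $n\ge3$ contributes at least $2\|a_n\|^2$. With $a^\perp=i\operatorname{Im}a_2+\Pi_{\ge3}a$, we get
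$$\mathcal D\ge2\|a^\perp\|^2-(4\lambda+o(1))\|a\|^2. \tag{9}$$

**The size of $a^\perp$.** The function $\ell=a-a^\perp$ is a quadratic polynomial with real quadratic part. By (8) and the dual of hypercontractivity, $\|\ell\|\le C\eta+C\delta\|a\|$. Thus
$$\|a\|\le C(\eta+\|a^\perp\|).$$

Suppose $\|a^\perp\|\le\eta/4$. Then $\|\ell\|\le C\eta$. Summing the exponential series with $\|\ell\|_{2k}\le2k\|\ell\|$ gives $\|e^\ell-1-\ell\|\le C\eta^2$. So $e^\ell$ belongs to $L^{r'}(\gamma)$ and corresponds to a member of $\mathcal G$. Since $\|\phi\|_{r'}\ge1$,
$$\eta\le\|\phi-e^\ell\|_{r'}\le\|W_1a^\perp\|_{r'}+\|(W_1-1)\ell\|+C\eta^2\le\tfrac12\eta+C\delta\eta+C\eta^2.$$
This is impossible for small $\eta_0$.

Hence $\|a^\perp\|\ge\eta/4$ and $\|a\|\le C\|a^\perp\|$, with $C$ independent of $\lambda$. Choose $\lambda$ small, and then $\eta_0$ small. Now (9) gives $\mathcal D\ge\eta^2/16$, which proves (4).

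### 3.2 From local to global

We run a monotone flow until it reaches the range of (4). This strategy comes from [Ch2, DEFFL]. Our flow is Eldan's stochastic localization [El], and its monotonicity is in the spirit of [Li1, Ja].

Let $\varrho(g)>\eta_0$ and $\|g\|_{r'}=1$. By continuity we may assume that $g$ has compact support. Let $X$ have density $|g|^{r'}$, and put $Y_s=sX+\mathcal B_s$, where $\mathcal B$ is an independent Brownian motion. Let $g_s$ be the $L^{r'}$-normalization of
$$g(x)\exp\big((Y_s\cdot x-s|x|^2/2)/r'\big).$$
Then $s\mapsto g_s$ is continuous in $L^{r'}$, and $|g_s|^{r'}$ is the conditional density of $X$ given $Y$ up to time $s$.

Let $k_h>0$ be such that $k_h^{r'}$ is the centered Gaussian density with covariance $I/h$. Given the past up to time $s$, the function $g_{s+h}$ is the normalization of $g_s\,k_h(\cdot-y)$, where $y$ has density $\|g_sk_h(\cdot-y)\|_{r'}^{r'}$.

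Let $\Psi(y,\cdot)$ be the Fourier transform of $g_sk_h(\cdot-y)$. The Fourier transform of $\Psi(y,\xi)$ in $y$, at the point $\xi'$, is $\hat g_s(\xi+\xi')\hat k_h(-\xi')$. Also $\|\hat k_h\|_r=b_r$. Beckner's and Minkowski's inequalities give
$$b_r\|\hat g_s\|_r\le b_r\|\Psi\|_{L^r_\xi L^{r'}_y}\le b_r\|\Psi\|_{L^{r'}_yL^r_\xi}.$$
This says exactly that $R(g_s)^{r'}$ is a submartingale.

Comparing $g\,k_s(\cdot-y)$ with $g(y)k_s(\cdot-y)\in\mathcal G$ gives
$$\mathbf E\,\varrho(g_s)^{r'}\le\iint|g(x)-g(y)|^{r'}k_s(x-y)^{r'}dx\,dy\longrightarrow0\qquad(s\to\infty).$$
So the first time $s_*$ at which $\varrho(g_s)=\eta_0$ is almost surely finite. Optional stopping and (4) give
$$R(g)^{r'}\le\mathbf E\,R(g_{s_*})^{r'}\le(1-c\delta\eta_0^2)^{r'}.$$
Since $\varrho\le1$, Theorem C follows. ∎

## 4. An almost sharp bound

In Sections 4–6, $\theta$ is smaller than a suitable absolute constant. Let $f$ be any maximizer with $\|f\|=1$. One exists by [Sh, Corollary 1.8]. Put
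$$u_t=U_tf,\qquad\nu(t)=\frac{\|u_t\|_r^q}{\mathbb E_s\|u_s\|_r^q},\qquad w=\nu^{1-\theta},\qquad F_t=\frac{|u_t|^{r-2}u_t}{\|u_t\|_r^r}.$$
Then
$$\|u_t\|_r^2=\|F_t\|_{r'}^{-2}=S\|G\|_r^2\,\nu(t)^\theta,\qquad \mathbb E_t\,w\|u_t\|_r^2=S\|G\|_r^2. \tag{10}$$

Call a function of $t$ *balanced* if its average against $e^{2it}$ vanishes. For $|\zeta|<1$ let
$$P_\zeta(t)=\frac{1-|\zeta|^2}{|e^{2it}-\zeta|^2}.$$
If $\zeta=e^{2it_0}\tanh(s/2)$, then
$$1/P_\zeta(t)=e^{-s}\cos^2(t-t_0)+e^s\sin^2(t-t_0). \tag{11}$$

Unitary dilations and the operators $U_s$ preserve the set of maximizers. They act on the measure $\nu\,dt$ by dilating $\tan t$ and translating $t$. They therefore realize all Möbius automorphisms of the circle $\{e^{2it}\}$, and these permute the measures $P_\zeta\,dt$ transitively. We use this for a center-of-mass normalization of Hersch's type.

**Lemma 4.** *After applying a symmetry to $f$, we have $\nu\le C$ and $w$ is balanced.*

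*Proof.* The Euler–Lagrange equation is $f=\mathbb E_s\,\nu(s)U_{-s}F_s$, in the weak sense. With (2) and (10) it gives
$$\nu(t)^{\theta/2}\le\mathbb E_s\,\nu(s)^{1-\theta/2}|\sin(t-s)|^{-\theta}. \tag{12}$$

*The function $\nu$ is bounded.* By the Hardy–Littlewood–Sobolev inequality, the positive operator
$$\mathcal Lg=|\sin|^{-\theta}*(1_{\{\nu>j\}}\nu^{1-\theta}g)$$
is a strict contraction on both $L^q$ and $L^{2q}$ when $j$ is large. By (12), $\nu^{\theta/2}\le\mathcal L\nu^{\theta/2}+\text{const}$. Iterating gives $\nu^{\theta/2}\in L^{2q}$, that is, $\nu\in L^2$. Then (12) gives $\nu\in L^\infty$.

*A uniform bound.* The function $\zeta\mapsto\mathbb E_t\,\nu\log(P_\zeta/\nu)$ tends to $-\infty$ at the boundary of the disc. Move a maximum point to $0$ by a symmetry. Then $\nu$ is balanced.

Let $m=\|\nu\|_\infty\ge1$. Fix $t$ and put
$$k(s)=\min\Big(m,\frac1{m\sin^2(t-s)}\Big),$$
so that $\mathbb E_sk\le C$. Divide (12) by $m^{\theta/2}$. Replacing $1/(m\sin^2(t-s))$ by $k(s)$ costs at most $m\,\mathbb E_s((m|\sin s|)^{-\theta}-1)_+\le C\theta$. Thus
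$$(\nu(t)/m)^{\theta/2}\le C\theta+\mathbb E_s\,\nu^{1-\theta/2}k^{\theta/2}.$$
The integrand is at most $\nu+\theta k$ everywhere. On $J=\{s:\sin^2(t-s)\ge\frac14\}$ it is at most $m^{-\theta/2}\nu+2\theta$. Balance gives $\mathbb E_s\,\nu\sin^2(t-s)=\frac12$, and hence $\mathbb E_s\,\nu1_J\ge\frac13$.

Taking the essential supremum over $t$ yields
$$1\le1+C\theta-\tfrac13(1-m^{-\theta/2}).$$
For small $\theta$ this implies $m\le C$.

*Balancing $w$.* The function $\zeta\mapsto\mathbb E_t\,\nu^{1-\theta}P_\zeta^\theta$ is at least $m^{-\theta}$ at $0$. It is everywhere at most $(1+C\theta)(1-|\zeta|^2)^\theta$. So it has a maximum point with $1-|\zeta|^2\ge c$. Moving this point to $0$ balances $w$ and changes $\|\nu\|_\infty$ by a bounded factor. ∎

The next lemma applies Hausdorff–Young to a windowed function, as in [Li2]. It then uses a multilinear expansion of the kind used for X-ray transforms in [Dr].

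**Lemma 5.** *Let $\mu(t)$ be balanced, with $0\le\mu\le C_0$ and $\mathbb E_t\mu=1$. If $\theta$ is small in terms of $C_0$, then*
$$\mathbb E_t\,\mu\|U_tg\|_r^2\le e^{C\theta\delta}\|G\|_r^2\|g\|^2\qquad(g\in L^2),$$
*with $C$ depending only on $C_0$.*

*Proof.* Constants in this proof may depend on $C_0$. We may take $g$ Schwartz with $\|g\|=1$.

*Step 1: passage to phase space.* Let $H_t(x,\xi)$ be the squared modulus of the Fourier transform of $(U_tg)\,G(\cdot-x)$ at $\xi$. This is the Husimi function, a probability density on $\mathbb R^{2d}$. It is the push-forward of $H=H_0$ under the phase-space rotation whose first component is $x_t=x\cos t+\xi\sin t$.

Put $\alpha=r'/2=1/(1+\delta)$. Apply Beckner's inequality for each $x$, take the $L^r_x$ norm, and use $b_r\le\|G\|_r^2$. This gives
$$\frac{\|U_tg\|_r^2}{\|G\|_r^2}\le\Big\|\int H_t^\alpha\,d\xi\Big\|_{L^{r/r'}_x}^{1/\alpha}.$$
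We have $1-r'/r=2\alpha\delta$ and $1-\alpha=\alpha\delta$. By duality there is a probability density $\sigma_t$ on $\mathbb R^d$ for which the right side equals
$$\Big(\int H\,\big(\sigma_t(x_t)^2/H\big)^{\alpha\delta}\Big)^{1/\alpha}.$$
Let $n=\lfloor1/\delta\rfloor$. By Jensen's inequality this is at most $\big(\int H^{1-1/n}\sigma_t(x_t)^{2/n}\big)^{n\delta}$.

Average in $t$, using Jensen's inequality and then Hölder's:
$$\mathbb E_t\,\mu\frac{\|U_tg\|_r^2}{\|G\|_r^2}\le I^\delta,\qquad I=\int_{\mathbb R^{2d}}\big(\mathbb E_t\,\mu\,\sigma_t(x_t)^{2/n}\big)^n=\mathbf E\int_{\mathbb R^{2d}}\prod_{i=1}^n\sigma_{t_i}(x_{t_i})^{2/n}.$$
Here the $t_i$ are independent with law $\mu\,dt/\pi$. It remains to show $I\le e^{C\theta}$.

*Step 2: the Brascamp–Lieb constant.* Put $e_i=(\cos t_i,\sin t_i)$. When $d=1$, the theorem of Brascamp and Lieb [BL] says that the supremum of the last integral over probability densities equals its supremum over centered Gaussians. This is
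$$\sup_{\lambda_i>0}\frac{\prod_i\lambda_i^{1/n}}{\sqrt{\det\mathcal M}},\qquad\mathcal M=\frac2n\sum_i\lambda_ie_ie_i^{\mathsf T}.$$
The matrix $Q=\sqrt{\det\mathcal M}\,\mathcal M^{-1}$ has determinant one, and
$$\sqrt{\det\mathcal M}=\frac1n\sum_i\lambda_i\,e_i\cdot Qe_i\ge\prod_i(\lambda_i\,e_i\cdot Qe_i)^{1/n}.$$
By (11), there is $\zeta$ with $e_i\cdot Qe_i=1/P_\zeta(t_i)$ for all $i$. Applying the case $d=1$ successively in each pair $(x_j,\xi_j)$, we obtain
$$I\le\mathbf E\,\sup_\zeta\prod_iP_\zeta(t_i)^{d/n}. \tag{13}$$

*Step 3: a moment bound.* We claim that there are $\tau,c>0$ with
$$\mathbb E_t\,\mu P_\zeta^\tau\le(1-|\zeta|^2)^c\quad\text{for all }\zeta. \tag{14}$$
For $\tau\le\frac14$, Jensen's inequality and $\mathbb E_t\,\mu|e^{2it}-\zeta|^{-1/2}\le C$ bound the left side by $(C(1-|\zeta|^2))^\tau$. This handles $s\ge s_0$ in (11), with $s_0$ independent of $\tau$.

For $s\le s_0$, note that
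$$\partial_s\log P_\zeta\big|_{s=0}=\cos2(t-t_0),\qquad\partial_s^2\log P_\zeta=-P_\zeta^2\sin^22(t-t_0).$$
Since $\mu$ is balanced and bounded, $\mathbb E_t\,\mu\log P_\zeta\le-c's^2$. Also $|\log P_\zeta|\le s$. For small $\tau$, therefore,
$$\mathbb E_t\,\mu P_\zeta^\tau\le1-\tau c's^2+\tau^2s^2\le e^{-\tau c's^2/2}.$$
As $1-|\zeta|^2\ge e^{-s^2/4}$, this proves (14).

*Step 4: the supremum.* For $F$ holomorphic in the disc and $k>1$, the weighted Bergman estimate is
$$\sup_\zeta|F(\zeta)|^2(1-|\zeta|^2)^k\le\frac{k-1}\pi\int|F|^2(1-|\zeta|^2)^{k-2}dA.$$
Apply it with $F=\prod_i(1-\zeta e^{-2it_i})^{-\tau}$ and $k=n\tau$. Since $n$ is large, (14) gives
$$\mathbf E\sup_\zeta\prod_iP_\zeta(t_i)^\tau\le\frac{n\tau}\pi\int(1-|\zeta|^2)^{cn-2}dA=\frac{n\tau}{cn-1}\le C.$$
Finally $d/n\le4\theta\le\tau$. By (13) and Jensen's inequality, $I\le C^{d/(n\tau)}\le e^{C\theta}$. ∎

From now on $f$ is normalized as in Lemma 4. Apply Lemma 5 to $\mu=w/\mathbb E_tw$ and use (10). This gives $1\le S\le e^{C\theta\delta}\,\mathbb E_tw$. For $0\le\nu\le C$ we have
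$$\nu^{1-\theta}\le1+(1-\theta)(\nu-1)-c\theta(\nu-1)^2,\qquad|w-1|\le|\nu-1|.$$
Consequently
$$S\le e^{C\theta\delta},\qquad1-C\theta\delta\le\mathbb E_tw\le1-c\theta\,\mathbb E_t(\nu-1)^2, \tag{15}$$
$$\mathbb E_t(w-1)^2\le\mathbb E_t(\nu-1)^2\le C\delta. \tag{16}$$

## 5. Every maximizer is close to a Gaussian

In Sections 5 and 6, $o(1)$ tends to zero as $\theta\to0$, uniformly in $d$ and $f$. A *coherent state* is a function $e^{i\xi\cdot x}G(x-y)$.

**Lemma 6.** *Some coherent state has inner product with $f$ of modulus $1-o(1)$.*

*Proof.* Define $\tilde r$ by $1-2/\tilde r=2\delta$, so that $(q/2,\tilde r)$ is admissible. Hölder's inequality gives $\|F_t\|^2\le\|u_t\|_{\tilde r}^2/\|u_t\|_r^4$. Apply (1) and the bound on $S$ in (15) to the pair $(q/2,\tilde r)$. With (10) and (3),
$$\mathbb E_t\,\nu\|F_t\|^2\le\frac{\mathbb E_t\,\nu^{1-2\theta}\|u_t\|_{\tilde r}^2}{\|G\|_r^4}\le1+C\theta\delta.$$
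Since $\langle F_t,u_t\rangle=1$, the function $e(t)=\|F_t-u_t\|^2=\|F_t\|^2-1$ satisfies
$$\mathbb E_t\,\nu e\le C\theta\delta. \tag{17}$$

Put $t'=t+\pi/2$, so that $\hat u_t=u_{t'}$. Then
$$\langle\hat F_t,F_{t'}\rangle=1+\langle\hat F_t-\hat u_t,F_{t'}-u_{t'}\rangle.$$
By Hölder's inequality, (2) and (10),
$$R(F_t)\ge(\nu(t)\nu(t'))^{\theta/2}\big(1-e(t)-e(t')\big).$$

Let $\Omega=\{t:\nu(t),\nu(t')\ge\frac12\}$. By (16), its complement has measure at most $C\delta$. Since $\mathbb E_t\nu=1$ and $\nu\le C$,
$$\mathbb E_t\,1_\Omega(-\log\nu)\le\mathbb E_t\,1_{\Omega^c}(\nu-1)+C\,\mathbb E_t(\nu-1)^2\le C\delta.$$
Use $y^{\theta/2}\ge1+\frac\theta2\log y$, the invariance of $\Omega$ under $t\mapsto t'$, and (17). We find
$$\mathbb E_t\,1_\Omega\big(1-R(F_t)\big)\le C\theta\delta.$$
Theorem C now gives $\mathbb E_t\,1_\Omega\big(\varrho(F_t)^2+e(t)\big)\le C\theta$. Hence there is $t_0$ such that $\varrho(F_t)^2+e(t)\le C\theta$ at both $t=t_0$ and $t=t_0+\pi/4$.

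Consider the map $z\mapsto|z|^{r'/2}\operatorname{sgn}z$. It is Hölder continuous of order $r'/2$, with an absolute constant. It preserves $\mathcal G$. It sends $F_t/\|F_t\|_{r'}$ to $|F_tu_t|^{1/2}\operatorname{sgn}u_t$, which is within $\sqrt{e(t)}$ of $u_t$ in $L^2$. So there are $L^2$-unit vectors $\Gamma_1,\Gamma_2\in\mathcal G$ with
$$\|u_{t_0}-\Gamma_1\|+\|u_{t_0+\pi/4}-\Gamma_2\|=o(1).$$

Up to a scalar, $\Gamma_2$ is a phase-space translate of a real function. Hence $|U_{\pi/4}\Gamma_2|$ is a translate of $|U_{-\pi/4}\Gamma_2|$. It follows that $|\hat\Gamma_1|$ is within $o(1)$ of a translate of $|\Gamma_1|$.

Let $\lambda_j$ be the eigenvalues of $2Q$, where $Q$ is the matrix of $\Gamma_1$. The inner product of two positive Gaussians is largest when their centers agree. Therefore
$$1-o(1)\le\prod_j\Big(\frac2{\lambda_j+\lambda_j^{-1}}\Big)^{1/2}\le\prod_j\Big(\frac2{\lambda_j^{1/2}+\lambda_j^{-1/2}}\Big)^{1/2}.$$
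The last product is the modulus of the inner product of $\Gamma_1$ with the coherent state having the same phase-space center. Finally, $U_{-t_0}$ preserves coherent states up to a phase. ∎

## 6. Proof of Theorem A

Phase-space translations preserve maximizers and do not change $\nu$. Translate so that $G$ has the largest overlap with $f$ among coherent states. Stationarity gives $f\perp x_jG$ for all $j$. By Lemma 6, $f$ is then a multiple of $G+h$, where
$$h=\Pi_{\ge2}h,\qquad\|h\|=o(1).$$
We show that $h=0$.

Write $h_t=U_th$ and take $M=M(\frac14)$ from Lemma 1. With $\epsilon=r/2-1=\delta/(1-\delta)$, define
$$\bar V=\frac{G^{r-2}}{\|G\|_r^r}=(1+\epsilon)^{d/2}e^{-\epsilon|x|^2},\qquad\Sigma_t=\max(1,M|h_t/G|^r),\qquad V_t=\bar V\Sigma_t^\delta,$$
$$K=\mathbb E_t\,w\,U_t^*V_tU_t,\qquad K_0=\mathbb E_t\,U_t^*\bar VU_t.$$
The operator $K$ is defined by its quadratic form, which Step 2 shows to be bounded.

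Apply Bernoulli's inequality and Lemma 1 with the probability measure $\bar VG^2dx$. By (10) and $S\ge1$,
$$1+\|h\|^2\le\mathbb E_tw+2\operatorname{Re}\mathbb E_t\,w\langle h_t,\bar VG\rangle+\big(1+\tfrac\delta4\big)\langle Kh,h\rangle+(r-2)\,\mathbb E_t\,w\!\int V_t(\operatorname{Re}h_t)^2. \tag{18}$$

**Step 1: the Gaussian potential.** Let $Z=|x|^2-d/2$. In terms of the annihilation operators $\mathsf a_j$,
$$Z=N+\tfrac12\sum_j(\mathsf a_j^2+\mathsf a_j^{*2}).$$
Cauchy–Schwarz gives $|\sum_j\langle\mathsf a_jg,\mathsf a_j^*g'\rangle|\le\|N^{1/2}g\|\,\|(N+d)^{1/2}g'\|$. Applying this on each eigenspace yields
$$\|Zg\|\le C\big\|\big((N+1)(N+d)\big)^{1/2}g\big\|.$$
We have $\bar V=c_*e^{-\epsilon Z}$, with $c_*=1+O(\theta\delta)$ and $\epsilon Z\ge-C\theta$. Hence
$$|\bar V-1|\le C\min(1,\delta(1+|Z|)),\qquad\bar V=c_*(1-\epsilon Z)+O(\delta^2Z^2).$$
It follows that
$$\|(\bar V-1)g\|\le C\sqrt d\,\|Dg\|,\qquad\|\Pi_{\ge3}(\bar VG)\|\le C\delta^2d\le C\theta\delta. \tag{19}$$

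Since $\bar V$ is even, $K_0=\sum_n\Pi_n\bar V\Pi_n$. On the eigenspace $N=n$, the expansion of $\bar V$ gives
$$(1-K_0)/\delta=n+O\big((n+1)(\theta+\delta n)\big).$$
This is at least $n/2-1$ for $n\le c_1/\delta$, where $c_1$ is a small absolute constant.

If $n>c_1/\delta$, then $n\ge d$. In a unit eigenfunction, $|x|^2$ then has mean at least $n$ and second moment at most $Cn^2$. By the Paley–Zygmund inequality, $|x|^2\ge n/2$ with probability at least $c$. On this eigenspace, therefore,
$$K_0\le e^{C\theta}\big(1-c(1-e^{-c_1/2})\big)\le1-c_2.$$
Altogether,
$$2+(1-K_0)/\delta\ge cD/\delta,\qquad(1-K_0)/\delta\ge\min(N,16)-o(1). \tag{20}$$

**Step 2: the set where the perturbation is large.** Let $E_t=\{\Sigma_t>1\}$ and
$$m_t=\int_{E_t}\Sigma_t\bar VG^2\le M\|h_t\|_r^r/\|G\|_r^r.$$
Then $m_t\le C$ by (10), (15) and Lemma 4. Also $\mathbb E_tm_t\le MS^{r/2}\|h\|^r=o(1)$.

Choose $B\to\infty$ with $B\,\mathbb E_tm_t\le1$. Let $\tilde V_t$ equal $B^\delta V_t$ on $E_t$ and $V_t$ elsewhere. Hölder's inequality gives
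$$\int\tilde V_t|U_tg|^2\le(1+Bm_t)^\delta\,\|U_tg\|_r^2/\|G\|_r^2.$$
Apply (1) with the weight $\nu(1+Bm_t)^{\delta/(1-\theta)}$, followed by Jensen's inequality and (15):
$$\mathbb E_t\,w\int\tilde V_t|U_tg|^2\le S\big(\mathbb E_t\,\nu(1+Bm_t)\big)^\delta\|g\|^2\le(1+C\delta)\|g\|^2.$$
Thus $\|K\|\le1+C\delta$. For a large absolute $\kappa\ge2$, the operator $A=\kappa+(1-K)/\delta$ satisfies
$$\langle Ag,g\rangle\ge\|g\|^2+\log B\ \mathbb E_t\,w\int_{E_t}V_t|U_tg|^2. \tag{21}$$

**Step 3: comparison of $K$ and $K_0$.** Write
$$K-K_0=\mathbb E_t\,w\,U_t^*(V_t-\bar V)U_t+\mathbb E_t(w-1)U_t^*(\bar V-1)U_t+(\mathbb E_tw-1).$$
By (15), (16) and (19), the sesquilinear forms of the last two terms are bounded by
$$C(\sqrt{d\delta}+\theta)\|g\|\,\|Dg'\|=o(1)\|g\|\,\|Dg'\|.$$

For the first term, put $Y_t=(V_t-\bar V)/\sqrt{V_t}$, which is supported in $E_t$. Let $\Sigma_t'=\max(1,\bar V\Sigma_t)$. Then $\int\Sigma'_tG^2\le C$. Since $\bar V\le2$,
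$$Y_t\le\sqrt{\bar V}(\Sigma_t^\delta-1)\le2\big((\Sigma_t')^\delta-1\big)+C\delta. \tag{22}$$
Use (22) and Lemma 2 for $\Pi_{\le1/\delta}g'$. For $\Pi_{>1/\delta}g'$ use $Y_t^2\le V_t$ and $\|K\|\le C$. This gives
$$\mathbb E_t\,w\|Y_tU_tg'\|^2\le C\|Dg'\|^2.$$
By Cauchy–Schwarz and (21), the form of the first term is at most $C(\log B)^{-1/2}\|Ag\|\,\|Dg'\|$.

So Lemma 3 applies with $\varepsilon=o(1)$. With (20) it yields
$$1-K\ge\delta\big(\min(N,16)-o(1)\big). \tag{23}$$

**Step 4: conclusion.** Consider the linear term of (18). We have
$$\langle h_t,\bar VG\rangle=\sum_{n\ge2,\ n\text{ even}}e^{-int}\langle\Pi_nh,\bar VG\rangle.$$
The term $n=2$ contributes nothing because $w$ is balanced. In the other terms we may replace $w$ by $w-1$. By (19), the linear term is at most $C\theta\delta\|h\|\,\mathbb E_t|\nu-1|$. By (15) and the arithmetic–geometric mean inequality, the first two terms on the right of (18) total at most
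$$1+C\theta\delta^2\|h\|^2.$$

For the last term, write $h=h'+h''$ with $h'=\Pi_{<16}h$. Since $\Pi_0h'=0$, we have $\mathbb E_t\|\operatorname{Re}U_th'\|^2=\frac12\|h'\|^2$. By (19), (22) and Lemma 2, $\|(V_t-1)U_th'\|=o(1)\|h'\|$ uniformly in $t$. Also $\mathbb E_t|w-1|=o(1)$.

Use $(x+y)^2\le\frac54x^2+5y^2$ and $\|K\|\le1+C\delta$. The last term of (18) is then at most
$$\delta\big(\tfrac54\|h'\|^2+10\|h''\|^2+o(1)\|h\|^2\big).$$
Insert these bounds and (23) into (18), and divide by $\delta$:
$$0\le\big(-2+\tfrac14+\tfrac54\big)\|h'\|^2+\big(-16+\tfrac14+10\big)\|h''\|^2+o(1)\|h\|^2\le-\big(\tfrac12-o(1)\big)\|h\|^2.$$

Hence $h=0$ when $\theta$ is below an absolute constant. Every maximizer is therefore a multiple of the image of $G$ under the symmetries used above. These images are exactly the Gaussians in Theorem A, and all of them attain $\mathbf G_{q,r}$. ∎

## 7. Proof of Theorem B

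We use analytic interpolation, as in Strichartz's original proof [St], with a normalization that makes the $L^2$ boundary operators unitary. Let $p=2+4/d$. For $\operatorname{Re}z>0$ define
$$\mathcal T_zF(t)=\frac{\Gamma(\frac{1+z}2)}{\sqrt\pi\,\Gamma(\frac z2)}\int_{\mathbb R}|t-s|^{z-1}e^{i(t-s)\Delta/2}F(s)\,ds.$$
By the $TT^*$ identity, $\mathbf S_{p,p}^2=\pi\|\mathcal T_1\|_{p'\to p}$.

For $0<\operatorname{Re}z<1$, conjugation by $F(t)\mapsto e^{-it\Delta/2}F(t)$ turns $\mathcal T_z$ into the Fourier multiplier in time with symbol
$$2^z\,\frac{\Gamma(\frac{1+z}2)}{\Gamma(\frac{1-z}2)}\,|\tau|^{-z}.$$
This symbol is unimodular when $\operatorname{Re}z=0$. Tested on simple functions of bounded support, the family is analytic, continuous up to that line, and of polynomial growth in vertical strips.

Let $1<X\le d/4$. Put $\delta_X=2X/(d+2)$ and define $p_X$ by $1-2/p_X=\delta_X$. Beckner's inequality gives
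$$\|e^{it\Delta/2}\|_{p_X'\to p_X}=b_{p_X}|t|^{-d\delta_X/2}.$$
On the line $\operatorname{Re}z=X$ the remaining time kernel is therefore $|t-s|^{\delta_X-1}$. Convolution with it has norm at most $C/\delta_X$ from $L^{p_X'}(\mathbb R)$ to $L^{p_X}(\mathbb R)$ [Li3]. By Stirling's formula, the Gamma factor in $\mathcal T_z$ is $O(|z|^{1/2})$ on this line. Hence
$$\big\|(1+z/X)^{-1}\mathcal T_z\big\|_{p_X'\to p_X}\le Cd\,b_{p_X}\qquad(\operatorname{Re}z=X).$$
On $\operatorname{Re}z=0$ the same family has $L^2$ norm at most one. Stein's interpolation theorem at $z=1$, together with (3), gives
$$\mathbf S_{p,p}^2\le\pi(1+1/X)(Cd\,b_{p_X})^{1/X}\le\exp\Big(-1+\frac{C\log d}X+\frac{CX^2}{d^2}\Big).$$
For large $d$ take $X=(d^2\log d)^{1/3}$. Then
$$\log\mathbf S_{p,p}\le-1/p+C(\log d/d)^{2/3}.$$

If $q\ge r$, then $q\ge p$. Hölder's inequality and conservation of mass give $\mathbf S_{q,r}\le\mathbf S_{p,p}^{p/q}$. Also $\log\mathbf G_{q,r}=-1/q+O(1/d)$ uniformly in $q$. This proves Theorem B for large $d$. The remaining dimensions are absorbed into $C$. ∎

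## References

- [Be] W. Beckner, *Inequalities in Fourier analysis*, Ann. of Math. 102 (1975).
- [BBCH] J. Bennett, N. Bez, A. Carbery, D. Hundertmark, *Heat-flow monotonicity of Strichartz norms*, Anal. PDE 2 (2009).
- [BL] H. J. Brascamp, E. H. Lieb, *Best constants in Young's inequality, its converse, and its generalization to more than three functions*, Adv. Math. 20 (1976).
- [Ca] E. Carneiro, *A sharp inequality for the Strichartz norm*, IMRN (2009).
- [Ch1] M. Christ, *A sharpened Hausdorff–Young inequality*, arXiv:1406.1210.
- [Ch2] M. Christ, *A sharpened Riesz–Sobolev inequality*, arXiv:1706.02007.
- [DEFFL] J. Dolbeault, M. Esteban, A. Figalli, R. Frank, M. Loss, *Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence*, Camb. J. Math. 13 (2025).
- [Dr] S. W. Drury, *$L^p$ estimates for the X-ray transform*, Illinois J. Math. 27 (1983).
- [El] R. Eldan, *Thin shell implies spectral gap up to polylog via a stochastic localization scheme*, GAFA 23 (2013).
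- [Fo] D. Foschi, *Maximizers for the Strichartz inequality*, JEMS 9 (2007).
- [Go] F. Gonçalves, *Orthogonal polynomials and sharp estimates for the Schrödinger equation*, IMRN (2019).
- [GN] F. Gonçalves, G. Negro, *Local maximizers of adjoint Fourier restriction estimates for the paraboloid, cone and sphere*, Anal. PDE 15 (2022).
- [GNO] F. Gonçalves, G. Negro, D. Oliveira e Silva, *Gaussians do not always maximize mixed-norm Strichartz inequalities for the Schrödinger equation*, arXiv:2609.11644.
- [GZ] F. Gonçalves, D. Zagier, *Strichartz estimates with broken symmetries*, arXiv:2011.02187.
- [HZ] D. Hundertmark, V. Zharnitsky, *On sharp Strichartz inequalities in low dimensions*, IMRN (2006).
- [Ja] S. Janson, *On complex hypercontractivity*, J. Funct. Anal. 151 (1997).
- [Li1] E. H. Lieb, *Gaussian kernels have only Gaussian maximizers*, Invent. Math. 102 (1990).
- [Li2] E. H. Lieb, *Integral bounds for radar ambiguity functions and Wigner distributions*, J. Math. Phys. 31 (1990).
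- [Li3] E. H. Lieb, *Sharp constants in the Hardy–Littlewood–Sobolev and related inequalities*, Ann. of Math. 118 (1983).
- [OT] T. Ozawa, Y. Tsutsumi, *Space-time estimates for null gauge forms and nonlinear Schrödinger equations*, Differential Integral Equations 11 (1998).
- [Sh] S. Shao, *Maximizers for the Strichartz and the Sobolev–Strichartz inequalities for the Schrödinger equation*, Electron. J. Differential Equations (2009).
- [St] R. Strichartz, *Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations*, Duke Math. J. 44 (1977).
- [Su] S. Suzuki, *A sharpened $L^8_tL^4_x$-Strichartz estimate for even initial data*, arXiv:2610.31543.
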